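\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{mytheorem}{Theorem}[subsection]
\newtheorem{lemma}[mytheorem]{Lemma}
\newtheorem{proposition}[mytheorem]{Proposition}
\newtheorem{definition}[mytheorem]{Definition}

\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\FF{{\mathbb F}}
\def\Af{{\mathbb A}_f}
\def\cO{{\mathcal O}}
\def\cG{{\mathcal G}}
\def\cA{{\mathcal A}}
\def\bG{{\mathbf G}}
\def\bT{{\mathbf T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\rb}{\bar\rho}
\newcommand{\lra}{\longrightarrow}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\coh}{H}
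\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\disc}{disc}

\begin{document}
\title[Iwasawa $\lambda$-invariants in degree prime to $p$]{Unbounded Iwasawa $\lambda$-invariants \\ for number fields of degree prime to $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime. We prove that there are integers $d$ prime to $p$ such that the $\lambda$-invariant of the cyclotomic $\ZZ_p$-extension is unbounded among number fields of degree $d$. One can take $d=2^pq$ for any prime power $q\equiv 1 \pmod p$. The result is unconditional: Iwasawa's conjecture $\mu=0$ is not assumed.
\end{abstract}

\maketitle

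\section{Introduction}\label{s:intro}

Let $p$ be an odd prime and let $\QQ_\infty$ be the $\ZZ_p$-extension of $\QQ$. For a number field $F$ we put $F_\infty:=F\QQ_\infty$ and write $A_F$ for the Sylow $p$-subgroup of the class group of $F$. Let $F_n$ be the $n$th layer of $F_\infty/F$ and let
$$X(F):=\varprojlim_n A_{F_n}$$
be the limit with respect to the norm maps. This is a finitely generated torsion module over $\ZZ_p[[\Gal(F_\infty/F)]]$. Its \textit{Iwasawa invariants} are denoted by $\mu(F)$ and
$$\lambda(F)=\dim_{\QQ_p}\QQ_p\otimes_{\ZZ_p}X(F).$$
If $F$ is a CM field, complex conjugation splits $A_F$ and $X(F)$ into plus and minus parts, and we write $\lambda^-(F)$, $\mu^-(F)$ for the invariants of $X(F)^-$.

Fix $p$ and an integer $d$. Is $\lambda(F)$ unbounded as $F$ runs through the number fields of degree $d$? If $2p$ divides $d$, the answer is yes, by Kida's formula for extensions of degree $p$. If $p\nmid d$, a field of degree $d$ contains no such extension, and to our knowledge unboundedness has not been established for any such pair $(p,d)$. Our main result, proved in \S\ref{su:proofmain}, provides such pairs for every odd $p$.

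\begin{theorem}\label{t:main}
Let $p$ be an odd prime, let $q>1$ be a prime power with $q\equiv1\pmod p$, and let $d$ be a positive multiple of $2^pq$. Then $\lambda^-(F)$, and hence $\lambda(F)$, is unbounded as $F$ runs through the CM fields of degree $d$.
\end{theorem}

Thus $\lambda$ is unbounded in a set of degrees prime to $p$ which has positive density and contains all large powers of $2$. Examples are $(p,d)=(3,32)$, $(5,352)$ and $(7,1024)$.

In \S\ref{s:cm} we take a suitable non-Galois totally real field $k$ of degree $q$, a CM quadratic extension $K/k$, and a cyclic extension $K'/K$ of degree $p$ with $\lambda^-(K')$ large. By adding up $p$ conjugates of the Iwasawa module of $K'$, we move this invariant to a field of degree prime to $p$. The difficulty is that Kida's formula for $K'/K$ requires $\mu^-(K)=0$. The theorem of Ferrero and Washington \cite{FW79} does not help, even together with its extension to $p$-extensions. Indeed, if a Galois extension of $\QQ$ is a $p$-extension of an abelian field, then all its subfields of degree prime to $p$ are abelian. We use instead the following auxiliary theorem, which is proved in \S\ref{su:proofindiv}.

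\begin{theorem}\label{t:indiv}
Let $k$ be a totally real field in which the odd prime $p$ is unramified. Let $S_+$ and $S_-$ be disjoint finite sets of finite places of $k$, with $S_-$ containing all places above $p$. Then there is a CM quadratic extension $K/k$ such that
\begin{enumerate}
\item $A_K^-=0$;
\item every place in $S_+$ splits in $K$;
\item no place in $S_-$ splits in $K$.
\end{enumerate}
\end{theorem}

The question above is best known for imaginary quadratic fields. For them, Ferrero's formula \cite{Fer80} shows that the analogous invariant for the prime $2$ is unbounded. For odd $p$, Ellenberg, Jain and Venkatesh \cite{EJV11} predict that every value of $\lambda$ occurs, while Horie \cite{Hor87} and Sands \cite{San93} found infinitely many fields with $\lambda=0$ and with $\lambda\geq2$ respectively. Our method does not reach the case $d=2$, because it needs $p$ to divide the degree of the Galois closure. Nor does it show that $\mu(F)=0$ for the fields $F$ we construct.

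The use of trace formulas to find class numbers prime to $p$ goes back to Hartung \cite{Har74} and Horie \cite{Hor87}. For $k=\QQ$, local conditions were imposed by Wiles \cite{Wil15} and by Beckwith, Raum and Richter \cite{BRR24}. Naito \cite{Nai91} treated totally real $k$ under an indivisibility hypothesis on $\zeta_k(-1)$, and \cite{Wil15} also contains results for totally real fields. Our field $k$ varies with $p$ fixed, and we have no control on $\zeta_k(-1)$. We therefore apply the trace formula to a Hilbert cusp form which is congruent to no other form in its space. Such a form is produced by Ramakrishna's lifting method \cite{Ram02}, in the formulation of Taylor \cite{Tay03}; Khare \cite{Kha03} used this method to isolate newforms over $\QQ$. For $p=3$, Theorem \ref{t:indiv} follows from the work of Datskovsky and Wright \cite{DW88}, as in the paper of Horie and Kimura \cite{HK99}.

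\section{Preparations}\label{s:prep}

Here we collect the known results on which the proofs rely.

\subsection{Iwasawa modules}\label{su:iw}
Write $V(F):=\QQ_p\otimes_{\ZZ_p}X(F)$.

\begin{lemma}\label{l:inv}
Let $F\subset F'$ be number fields with $F'\cap\QQ_\infty=\QQ$. Extension of ideals gives an injection $V(F)\to V(F')$. If $F'/F$ is Galois with group $J$, the image is $V(F')^J$.
\end{lemma}

\begin{proof}
We have $F'_n=F'\otimes_FF_n$. Hence the extension and norm maps between $A_{F_n}$ and $A_{F'_n}$ commute with the transition maps. Their compositions are multiplication by $[F':F]$ and, in the Galois case, the action of $\sum_{g\in J}g$. Pass to the limit and invert $p$.
\end{proof}

The next criterion is well known.

\begin{lemma}\label{l:criterion}
Let $K$ be a CM field with maximal totally real subfield $k$. If $A_K^-=0$ and no place of $k$ above $p$ splits in $K$, then $X(K)^-=0$.
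\end{lemma}

\begin{proof}
Put $\Gamma=\Gal(K_\infty/K)$. Let $Y$ be the Galois group over $K$ of the largest abelian pro-$p$ extension of $K$ which is unramified over $K_\infty$. There is an exact sequence
$$0\lra X(K)_\Gamma\lra Y\lra\Gamma\lra0,$$
and complex conjugation $c$ acts trivially on $\Gamma$. Thus $Y^-=X(K)^-_\Gamma$. The inertia groups in $Y$ are trivial away from $p$. Those above $p$ inject into $\Gamma$, and they are stable under $c$ because $c$ fixes each place above $p$. So they lie in $Y^+$, and $Y^-=Y/Y^+$ is a quotient of $A_K^-=0$. Now use Nakayama's lemma.
\end{proof}

\begin{mytheorem}[Kida \cite{Kid80}]\label{t:kida}
Let $K'/K$ be a Galois $p$-extension of CM fields. Suppose that $K$ contains no primitive $p$th root of unity and that $\mu^-(K)=0$. Then $\mu^-(K')=0$ and
$$\lambda^-(K')=[K'_\infty:K_\infty]\,\lambda^-(K)+\sum_w(e_w-1).$$
Here $w$ runs through the finite places of $(K'_\infty)^+$ which are prime to $p$ and split in $K'_\infty$, and $e_w$ is the ramification index of $w$ over $K_\infty^+$.
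\end{mytheorem}

\subsection{Hilbert modular forms}\label{su:hmf}
Let $k$ be totally real. We write $G_k$ for its absolute Galois group, $G_v$ for a decomposition group at $v$, and $\Fr_v$ for an arithmetic Frobenius. Let $\kappa\colon G_k\to\ZZ_p^\times$ be the cyclotomic character and $\omega$ its reduction modulo $p$. A \textit{sign} at a finite place $v$ is an unramified character $G_v\to\{\pm1\}$, which we also view as a character of $k_v^\times$.

\subsubsection{}\label{sss:lg}
Fix an isomorphism $\bar\QQ_p\simeq\mathbb C$. By a \textit{form} we mean a cuspidal automorphic representation $\pi$ of $\GL_2$ over $k$, of parallel weight $2$ and trivial central character. Attached to $\pi$ is a representation
$$\rho_\pi\colon G_k\lra\GL_2(\bar\QQ_p)$$
of determinant $\kappa$. If $v\nmid p$ and $\pi_v$ is unramified, then $\tr\rho_\pi(\Fr_v)$ is the eigenvalue of the Hecke operator $T_v$. The representation $\rho_\pi$ is compatible with the local Langlands correspondence at every finite place (\cite{Car86}, \cite{Tay89} for $v\nmid p$, and \cite{Wil88}, \cite{Sai09}, \cite{Ski09} for $v\mid p$). Since each $\pi_v$ is infinite dimensional, this has the following consequences, where $\St$ is the Steinberg representation.
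\begin{enumerate}
\item[(H-1)] For $v\nmid p$, $\pi_v$ is unramified if and only if $\rho_\pi$ is unramified at $v$.
\item[(H-2)] For any finite $v$ and any sign $\varepsilon$ at $v$, we have $\pi_v\simeq\St\otimes\varepsilon$ if and only if $\rho_\pi$ contains a line on which $G_v$ acts by $\varepsilon\kappa$.
\end{enumerate}

\subsubsection{}
We need one modularity statement.

\begin{mytheorem}\label{t:modular}
Let $p\geq5$ be unramified in $k$. Let $E/k$ be an elliptic curve with split multiplicative reduction at all places above $p$, such that the images of $G_k$ on $E[3]$ and $E[p]$ contain $\SL_2(\FF_3)$ and $\SL_2(\FF_p)$. Let $\rho\colon G_k\to\GL_2(\ZZ_p)$ be a continuous, finitely ramified lifting of $E[p]$ with determinant $\kappa$. Suppose that for each $v\mid p$ it contains a line on which $G_v$ acts by $\kappa$. Then $\rho\simeq\rho_\pi$ for some form $\pi$.
\end{mytheorem}

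\begin{proof}
The module $E[3]$ is absolutely irreducible over $k(\zeta_3)$, so $E$ is modular by \cite[Theorem 3]{FLS15}. Its form is ordinary at $p$. For $v\mid p$, both $\rho|_{G_v}$ and the Tate module of $E$ are extensions of $1$ by $\kappa$, and the reductions $1$ and $\omega$ of these characters are distinct. The assertion is now a case of the ordinary modularity lifting theorem of Skinner and Wiles \cite[Theorem 5.1]{SW01}.
\end{proof}

\section{Rigid liftings and relative class numbers}\label{s:rigid}

Let $k$, $S_+$ and $S_-$ be as in Theorem \ref{t:indiv}. After enlarging $S_+$, we may assume that it is non-empty. We also fix a finite place $v_0\notin S_+\cup S_-$. Except in \S\ref{sss:three}, we assume throughout this section that $p\geq5$.

\subsection{The residual representation}\label{su:residual}

\begin{lemma}\label{l:curve}
There is a semistable elliptic curve $E/k$ such that
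\begin{enumerate}
\item at each $v\in S_+\cup S_-\cup\{v_0\}$, it has split multiplicative reduction and its Tate parameter has valuation $1$;
\item the image of $G_k$ on $E[3]$ contains $\SL_2(\FF_3)$, and the image on $E[p]$ is $\GL_2(\FF_p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The curve $y^2+xy=x^3+t$ has $c_4=1$ and discriminant $-t(1+432t)$. It is therefore semistable for every non-zero $t\in\cO_k$. It satisfies (1) if $t$ has valuation $1$ at the given places, which is a congruence condition.

Let $m\in\{3,p\}$. The $j$-invariant has degree $2$ as a function of $t$. Hence the projective image of Galois on the $m$-torsion over $\bar k(t)$ has index at most $2$ in $\PSL_2(\FF_m)$. This group has no subgroup of index $2$, and no proper subgroup of $\SL_2(\FF_m)$ maps onto it. So the image over $\bar k(t)$ is $\SL_2(\FF_m)$. By Hilbert's irreducibility theorem, the image of $G_k$ contains $\SL_2(\FF_m)$ for all $t\in\cO_k$ outside a thin set, and a thin set contains no congruence class \cite[\S9 and \S13]{Ser97}. Finally, $\omega$ is onto $\FF_p^\times$ because $p$ is unramified in $k$.
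\end{proof}

Fix such a curve and let $\rb\colon G_k\to\GL_2(\FF_p)$ be the representation on $E[p]$. Let $S_0$ be the set of finite places where $\rb$ is ramified. It contains $S_+\cup S_-\cup\{v_0\}$. Let $\fg$ be the module of trace zero endomorphisms of $\rb$. The trace form identifies $\fg(1)$ with $\Hom(\fg,\mu_p)$.

\subsection{Local conditions}\label{su:local}

\subsubsection{Special places}\label{sss:special}
At $v\in S_0$ the curve $E$ has multiplicative reduction. So there is a sign $\varepsilon_v$ with
\begin{equation}\label{e:shape}
\rb|_{G_v}\simeq\varepsilon_v\otimes\begin{pmatrix}\omega&*\\0&1\end{pmatrix},
\end{equation}
where $*$ is the Kummer class of the Tate parameter. This extension does not split. For $v\nmid p$ the reason is that $\rb$ is ramified, and for $v\mid p$ it is that the parameter has valuation $1$.

Call a finite place $v\notin S_0$ \textit{auxiliary} if $\Nm v\not\equiv\pm1\pmod p$ and the eigenvalues of $\rb(\Fr_v)$ are $\Nm v$ and $1$. Then \eqref{e:shape} holds with $\varepsilon_v:=1$, and $\omega^2\neq1$ on $G_v$. We say that $v$ is \textit{special} if it lies in $S_0$ or is auxiliary. In both cases the following holds, also after extension of scalars.
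\begin{enumerate}
\item[({\bf L})] The vectors of $\rb$ on which $G_v$ acts by $\varepsilon_v\omega$ form a line $l_v$. If $\varepsilon\neq\varepsilon_v$ is a sign, there is no line on which $G_v$ acts by $\varepsilon\omega$.
\end{enumerate}

For $v$ special, let $\fn_v\subset\fg$ consist of the endomorphisms which kill $l_v$. Then $\fn_v\simeq\mu_p$ as a $G_v$-module. Put
$$L_v:=\operatorname{Im}\big(\coh^1(G_v,\fn_v)\lra\coh^1(G_v,\fg)\big).$$
Write $d_v=[k_v:\QQ_p]$ if $v\mid p$, and $d_v=0$ otherwise.

\begin{lemma}\label{l:dim}
For $v$ special, $\dim L_v=\dim\coh^0(G_v,\fg)+d_v$.
\end{lemma}

\begin{proof}
Restriction to $l_v$ gives $\fg/\fn_v\simeq\Hom(l_v,\rb)$. So $\coh^0(G_v,\fg/\fn_v)$ has dimension $1$ by ({\bf L}). By Kummer theory,
$$\dim\coh^1(G_v,\fn_v)=1+\dim\coh^0(G_v,\fn_v)+d_v.$$
The lemma follows from the exact sequence
$$0\to\coh^0(G_v,\fn_v)\to\coh^0(G_v,\fg)\to\coh^0(G_v,\fg/\fn_v)\to\coh^1(G_v,\fn_v)\to L_v\to0.$$
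\end{proof}

\subsubsection{Liftings}
From now on $S$ denotes a finite set of special places containing $S_0$. Let $\cO$ be the ring of integers of a finite extension of $\QQ_p$, with uniformizer $\varpi$, and let $R$ be $\cO$ or $\cO/\varpi^m$.

\begin{definition}\label{d:type}
A continuous lifting $\rho\colon G_k\to\GL_2(R)$ of $\rb$ is of type $S$ if it has determinant $\kappa$, is unramified at the finite places outside $S$, and for every $v\in S$ the module $R^2$ has a free direct summand of rank one on which $G_v$ acts by $\varepsilon_v\kappa$.
\end{definition}

\begin{lemma}\label{l:line}
For each $v\in S$, the summand in Definition \ref{d:type} is unique.
\end{lemma}

\begin{proof}
Choose a basis $e_1,e_2$ in which $\rho|_{G_v}=\varepsilon_v\otimes\left(\begin{smallmatrix}\kappa&b\\0&1\end{smallmatrix}\right)$. By ({\bf L}), a second such summand is generated by $e_1+ae_2$ with $a\in\varpi R$. The condition on the action says that
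$$a\,b(g)=a\,(\kappa(g)-1)=0\quad\text{for all }g\in G_v.$$
Since \eqref{e:shape} is non-split or $\omega\neq1$ on $G_v$, some $b(g)$ or some $\kappa(g)-1$ is a unit. Hence $a=0$.
\end{proof}

\subsection{The Selmer groups}\label{su:selmer}
This subsection is an instance of the method of \cite{Ram02} and \cite[\S1]{Tay03}. Let $G_S$ be the Galois group of the maximal extension of $k$ unramified outside $S$ and infinity. Define
$$\Sel_S:=\Ker\Big(\coh^1(G_S,\fg)\lra\bigoplus_{v\in S}\coh^1(G_v,\fg)/L_v\Big).$$
Define $\Sel_S^*\subset\coh^1(G_S,\fg(1))$ in the same way, using the annihilators of the $L_v$ under local duality.

The modules $\fg$ and $\fg(1)$ have no $G_k$-invariants. Also $\dim\coh^0(G_v,\fg)=1$ at each real place, since $\rb$ is odd. The Greenberg--Wiles formula \cite[Theorem 8.7.9]{NSW08} and Lemma \ref{l:dim} give
\begin{equation}\label{e:balance}
\dim\Sel_S-\dim\Sel_S^*=\sum_{v\mid p}d_v-[k:\QQ]=0.
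\end{equation}

\begin{lemma}\label{l:cheb}
Let $\phi\in\coh^1(G_S,\fg)$ and $\psi\in\coh^1(G_S,\fg(1))$ be non-zero. There is an auxiliary place $w\notin S$ at which both have non-zero restriction.
\end{lemma}

\begin{proof}
Put $k'=k(E[p])$, so that $\Gal(k'/k)=\GL_2(\FF_p)$ and $\fg(1)=\fg\otimes\det$. The centre acts on $\fg(1)$ by $z\mapsto z^2$, which is non-trivial as $p\geq5$. Hence $\coh^1(\GL_2(\FF_p),\fg(1))=0$, and the irreducible modules $\fg$ and $\fg(1)$ are not isomorphic.

Let $N_0$ be the group of upper unipotent matrices. Then $\coh^1(N_0,\fg)$ is one dimensional, and $\operatorname{diag}(a,b)$ acts on it by $(b/a)^2$. This character is non-trivial too. Since $N_0$ is a Sylow $p$-subgroup, we get $\coh^1(\GL_2(\FF_p),\fg)=0$.

Thus $\phi$ and $\psi$ restrict to non-zero equivariant homomorphisms on $G_{k'}$, and
$$(\phi,\psi)\colon G_{k'}\lra\fg\oplus\fg(1)$$
is onto. Choose cocycles for $\phi$ and $\psi$, and choose $\sigma\in G_k$ with $\rb(\sigma)=\operatorname{diag}(2,1)$. It has the eigenvalue $1$ on both $\fg$ and $\fg(1)$. After multiplying $\sigma$ by an element of $G_{k'}$, we have
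$$\phi(\sigma)\notin(\sigma-1)\fg,\qquad\psi(\sigma)\notin(\sigma-1)\fg(1).$$
By Chebotarev's theorem there is $w\notin S$ whose Frobenius is conjugate to $\sigma$ in the extension of $k'$ cut out by $\phi$ and $\psi$. Since $2\not\equiv\pm1\pmod p$, this place is as required.
\end{proof}

\begin{lemma}\label{l:kill}
There is a set $S$ with $\Sel_S=\Sel_S^*=0$.
\end{lemma}

\begin{proof}
Suppose $0\neq\phi\in\Sel_S$. By \eqref{e:balance} there is a non-zero $\psi\in\Sel_S^*$. Take $w$ as in Lemma \ref{l:cheb}. Over $G_w$ we have $\fg=\fn_w\oplus\FF_p\oplus\FF_p(-1)$. The unramified subgroups $\coh^1_{ur}(G_w,\fg)$ and $\coh^1_{ur}(G_w,\fg(1))$ are one dimensional and are exact annihilators of each other. The first comes from the summand $\FF_p$, so it meets $L_w$ trivially. The second is spanned by $\psi|_{G_w}$.

Let $x\in\Sel_{S\cup\{w\}}$. The local pairings of $x$ and $\psi$ vanish away from $w$, hence also at $w$ by global reciprocity. So $x$ is unramified at $w$. It follows that $x\in\Sel_S$ and $x|_{G_w}=0$. Thus $\Sel_{S\cup\{w\}}$ is a subspace of $\Sel_S$ not containing $\phi$. We conclude by induction, starting from $S_0$, and by \eqref{e:balance}.
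\end{proof}

We fix such a set $S$ for the rest of the section.

\begin{proposition}\label{p:rigid}
There is a lifting $\rho\colon G_k\to\GL_2(\ZZ_p)$ of type $S$. Every lifting of type $S$ over a ring $\cO$ as above is isomorphic to $\rho\otimes\cO$.
\end{proposition}

\begin{proof}
Since $\Sel_S^*=0$, Poitou--Tate duality shows that the map defining $\Sel_S$ is onto and that
$$\coh^2(G_S,\fg)\lra\bigoplus_{v\in S}\coh^2(G_v,\fg)$$
is injective. Let $\rho_m$ be a lifting of type $S$ over $\ZZ/p^m$. For $v\in S$, the twist $\varepsilon_v\otimes\rho_m|_{G_v}$ is an extension of $1$ by $\kappa$. It is therefore given by an element of $k_v^\times/(k_v^\times)^{p^m}$. Lifting this element, we get a lifting $\tau_v$ of $\rho_m|_{G_v}$ to $\ZZ/p^{m+1}$ of the same shape.

The obstruction to lifting $\rho_m$ to a representation of $G_S$ over $\ZZ/p^{m+1}$ with determinant $\kappa$ is thus locally trivial, hence zero. Such a lifting differs from $\tau_v$ by a class in $\coh^1(G_v,\fg)$. After modifying it by a global cocycle, we may assume that this class lies in $L_v$ for every $v\in S$. Changing $\tau_v$ by a cocycle with values in $\fn_v$ preserves its shape, so the modified lifting is of type $S$. Passing to the limit over $m$ gives $\rho$.

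Now let $\rho'$ be of type $S$ over $\cO$, with residue field $\FF$, and suppose that $\rho'\equiv\rho\pmod{\varpi^m}$ for some $m\geq1$. Write
$$\rho'\equiv(1+\varpi^mx)\rho\pmod{\varpi^{m+1}},$$
where $x$ is a cocycle on $G_S$ with values in $\fg\otimes\FF$. Let $v\in S$. By Lemma \ref{l:line}, the summands attached to $\rho$ and $\rho'$ at $v$ agree modulo $\varpi^m$. Conjugating $\rho'|_{G_v}$ by a matrix congruent to $1$ modulo $\varpi^m$, we can make them equal. This changes $x|_{G_v}$ by a coboundary, and afterwards $x|_{G_v}$ has values in $\fn_v\otimes\FF$. So the class of $x$ lies in $\Sel_S\otimes\FF=0$. Hence a conjugate of $\rho'$ by a matrix congruent to $1$ modulo $\varpi^m$ agrees with $\rho$ modulo $\varpi^{m+1}$. The product of these matrices over all $m$ converges and conjugates $\rho'$ to $\rho$.
\end{proof}

\subsection{A Hecke module of rank one}\label{su:hecke}
Let $D$ be the quaternion algebra over $k$ ramified exactly at the infinite places, at the places of $S-(S_+\cup\{v_0\})$ and, if this is needed to make their number even, at $v_0$. Let $\bG$ be the algebraic group $D^\times/k^\times$ and let $\Af$ be the ring of finite adeles of $k$. Define $U=\prod_vU_v\subset\bG(\Af)$ as follows.
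\begin{enumerate}
\item If $v\notin S$, then $U_v=\PGL_2(\cO_v)$.
\item If $D$ is ramified at $v$, then $U_v$ is the image of the unit group of the maximal order of $D_v$.
\item At the other $v\in S$, the group $U_v$ is the Iwahori subgroup, formed by the elements of $\PGL_2(\cO_v)$ which are upper triangular modulo $v$.
\end{enumerate}
Let $\cA$ be the module of $\ZZ_p$-valued functions on the finite set $\bG(k)\backslash\bG(\Af)/U$. We give $U$ volume $1$. Then the compactly supported $U$-bi-invariant functions $\bG(\Af)\to\ZZ_p$ act on $\cA$.

Let $\mathbb T$ be the $\ZZ_p$-algebra of endomorphisms of $\cA$ generated by the $T_v$ with $v\notin S$. Let $\fm$ be its ideal generated by $p$ and the elements $T_v-\tr\rb(\Fr_v)$. For $v\in S_+$, let $u_v$ be the characteristic function of $U_v\operatorname{diag}(\varpi_v,1)U_v$, where $\varpi_v$ is a uniformizer of $k_v$.

\begin{proposition}\label{p:rankone}
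The ideal $\fm$ is maximal, and $\cA_\fm$ is free of rank one over $\ZZ_p$. Each $u_v$, $v\in S_+$, acts on it by $\pm1$.
\end{proposition}

\begin{proof}
By \cite{JL70}, the space $\cA\otimes\bar\QQ_p$ is the direct sum of the $U$-invariants of the automorphic representations of $\bG$ which are trivial at infinity, each taken once. These are the characters $\eta\circ\operatorname{Nrd}$, for certain $\eta$ with $\eta^2=1$, and the transfers of the forms which are square integrable at all places where $D$ is ramified.

By Theorem \ref{t:modular}, the lifting $\rho$ of Proposition \ref{p:rigid} is $\rho_\pi$ for a form $\pi$. By (H-1) and (H-2), $\pi$ is unramified outside $S$ and $\pi_v\simeq\St\otimes\varepsilon_v$ for $v\in S$. So $\pi$ transfers to $\bG$ and contributes exactly one dimension to $\cA\otimes\bar\QQ_p$. In particular $\fm$ is a proper, hence maximal, ideal. The operator $u_v$ acts by $\pm1$ on the Iwahori fixed line of $\St\otimes\varepsilon_v$.

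It remains to show that nothing else contributes to $\cA_\fm$. On $\eta\circ\operatorname{Nrd}$ the operator $T_v$ acts by the trace of $\Fr_v$ on $\eta\oplus\eta\kappa$. Since $\rb$ is irreducible, the theorems of Chebotarev and Brauer--Nesbitt exclude these characters. They also show that if a form $\pi'$ contributes, then $\rho_{\pi'}$ can be realized as a lifting of $\rb$ over some $\cO$. This lifting is unramified outside $S$.

Let $v\in S$. We claim that $\pi'_v\simeq\St\otimes\varepsilon$ for some sign $\varepsilon$. If $D$ is ramified at $v$, this follows from the choice of $U_v$. Otherwise $v\in S_0$ and $v\nmid p$, so $\pi'_v$ is ramified by (H-1). It has an Iwahori fixed vector, which proves the claim. By (H-2), $\rho_{\pi'}$ has a line on which $G_v$ acts by $\varepsilon\kappa$. This line meets $\cO^2$ in a direct summand, and ({\bf L}) gives $\varepsilon=\varepsilon_v$.

Thus $\rho_{\pi'}$ is of type $S$. Proposition \ref{p:rigid} and strong multiplicity one yield $\pi'=\pi$.
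\end{proof}

\subsection{The proof of Theorem \ref{t:indiv}}\label{su:proofindiv}

\subsubsection{The case $p\geq5$}
The projector from $\cA$ to $\cA_\fm$ belongs to $\mathbb T$, so it is a polynomial over $\ZZ_p$ in the $T_v$, $v\notin S$. Multiply it by $\prod_{v\in S_+}u_v$. We obtain a compactly supported $U$-bi-invariant function $f\colon\bG(\Af)\to\ZZ_p$, and by Proposition \ref{p:rankone}
\begin{equation}\label{e:unit}
\tr(f\mid\cA)=\pm1.
\end{equation}

Suppose that $\gamma\in D^\times$ has a $\bG(\Af)$-conjugate in the support of $f$, and let $v\in S_+$. Every element in the support of $u_v$ is represented by an integral matrix whose trace is a unit and whose determinant has valuation $1$. By Hensel's lemma this matrix has two distinct eigenvalues in $k_v$. Since $S_+\neq\emptyset$, the element $\gamma$ is not central and its reduced trace is non-zero. Moreover the quadratic extension $K_\gamma:=k(\gamma)$ is split at all places of $S_+$. As $K_\gamma$ embeds in $D$, it is a CM field in which no place of $S_-$ splits. So $K_\gamma$ satisfies (2) and (3).

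Since $\tr\gamma\neq0$, a relation $g\gamma g^{-1}=a\gamma$ with $a$ a scalar forces $a=1$. Hence the centralizer of $\gamma$ in $\bG$ is the torus $\bT_\gamma=K_\gamma^\times/k^\times$. Let $C_\gamma$ be the maximal compact subgroup of $\bT_\gamma(\Af)$. It is open, and we give it volume $1$. The group $\bG(k)$ is discrete and cocompact in $\bG(\Af)$, so the trace formula reads
\begin{equation}\label{e:trace}
\tr(f\mid\cA)=\sum_\gamma\frac{h_\gamma}{w_\gamma}\,O_\gamma(f).
\end{equation}
The sum is over the finitely many conjugacy classes of $\bG(k)$ represented by elements $\gamma$ as above, and
$$h_\gamma=|\bT_\gamma(k)\backslash\bT_\gamma(\Af)/C_\gamma|,\qquad w_\gamma=|\bT_\gamma(k)\cap C_\gamma|,$$
$$O_\gamma(f)=\sum_{x\in\bT_\gamma(\Af)\backslash\bG(\Af)/U}\frac{f(x^{-1}\gamma x)}{\vol(\bT_\gamma(\Af)\cap xUx^{-1})}.$$
For the characteristic function of a double coset, the trace formula is an identity of rational numbers. It therefore holds for $\ZZ_p$-valued functions by linearity.

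Each $\bT_\gamma(\Af)\cap xUx^{-1}$ is an open subgroup of $C_\gamma$, so $O_\gamma(f)\in\ZZ_p$. If $y\in K_\gamma^\times$ had order $p$ modulo $k^\times$, then $y/\bar y$ would be a primitive $p$th root of unity in $K_\gamma$. This is impossible because $[k(\zeta_p):k]=p-1>2$. Hence $p\nmid w_\gamma$. Finally, the image of the unit ideles of $K_\gamma$ has $2$-power index in $C_\gamma$. So, up to a power of $2$, the number $h_\gamma$ is the order of the class group of $K_\gamma$ modulo the image of the class group of $k$. Its $p$-part is $|A_{K_\gamma}^-|$.

By \eqref{e:unit} and \eqref{e:trace}, some $h_\gamma$ is prime to $p$. The field $K=K_\gamma$ then satisfies (1) as well. \qed

\subsubsection{The case $p=3$}\label{sss:three}
We use the counting theorem of Datskovsky and Wright \cite{DW88}, in the form given in \cite[Theorem 2]{BSW15}. Let $n\in\{2,3\}$. For each place $v$ of $k$, let $\Sigma_v$ be a non-empty set of \'etale $k_v$-algebras of degree $n$. Assume that for almost all $v$ it contains all algebras whose discriminant has valuation at most $1$. Consider the isomorphism classes of extensions $L/k$ of degree $n$ whose Galois closure has the full symmetric group, with $L\otimes k_v\in\Sigma_v$ for all $v$ and $\Nm\disc(L/k)\leq x$. Counted with weight $|\Aut(L/k)|^{-1}$, their number is asymptotic to
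$$\frac x2\,\operatorname{Res}_{s=1}\zeta_k(s)\prod_{v\mid\infty}\Big(\sum_{L_v\in\Sigma_v}\frac1{|\Aut L_v|}\Big)\prod_{v\nmid\infty}\Big(\sum_{L_v\in\Sigma_v}\frac{1-(\Nm v)^{-1}}{|\Aut L_v|\,\Nm\disc L_v}\Big).$$

For $n=2$, let the $\Sigma_v$ describe the CM extensions $K/k$ satisfying (2) and (3). For $n=3$, take the algebras $k_v\times K_v$ with $K_v$ allowed, together with the unramified cubic field whenever $v$ is finite and $K_v=k_v\times k_v$ is allowed. Since $\frac16+\frac13=\frac12$, the local factors are the same in the two cases. Quadratic extensions have weight $\frac12$ and non-Galois cubic extensions have weight $1$. So there are asymptotically half as many cubic extensions as quadratic ones.

If one of our fields $K$ has $A_K^-\neq0$, it has an unramified cubic extension which is Galois and non-abelian over $k$. A cubic subextension over $k$ has quadratic resolvent $K$ and is nowhere totally ramified. It is therefore among those counted, it has the same discriminant as $K/k$, and it determines $K$. Hence asymptotically at least half of the fields $K$ have $A_K^-=0$. \qed

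\section{CM fields of degree prime to $p$}\label{s:cm}

Let $p$ be any odd prime and let $q$ be as in Theorem \ref{t:main}. Fix $n\geq0$ and a prime $\ell\equiv1\pmod{p^{n+1}}$. We shall construct a CM field $F$ of degree dividing $2^pq$ with $\lambda^-(F)\geq(p-1)p^n$.

\subsection{The fields $k$ and $M$}\label{su:real}
Let $B$ be the subfield of $\QQ(\zeta_\ell)$ of degree $p$. It is totally real, totally ramified at $\ell$, and unramified at every other prime.

\begin{lemma}\label{l:M}
There is a totally real Galois extension $M/\QQ$, containing $B$ and unramified at $p$, such that
$$\Gal(M/\QQ)\simeq\FF_q\rtimes P.$$
Here $P$ has order $p$, acts on $\FF_q$ through an isomorphism with $\mu_p\subset\FF_q^\times$, and is the inertia group of a prime $\mathfrak L$ of $M$ above $\ell$.
\end{lemma}

\begin{proof}
Write $q=q_0^a$ with $q_0$ prime, and choose distinct primes $s_1,\dots,s_a\neq p$ which split completely in $B$. Since $q_0$ is prime, the Grunwald--Wang theorem \cite[\S9.2]{NSW08} provides characters $\eta_1,\dots,\eta_a\colon G_B\to\ZZ/q_0$ with prescribed components at finitely many places. We require $\eta_i$ to be non-trivial at one place above $s_i$, and trivial at the infinite places and at all other places above $p\ell s_1\cdots s_a$.

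Restriction to the places above the $s_i$ shows that the $pa$ conjugates of the $\eta_i$ are linearly independent. They cut out a Galois extension $M_0/\QQ$ such that $\Gal(M_0/B)$ is free of rank $a$ over $\FF_{q_0}[\Gal(B/\QQ)]$. Let $\Gal(B/\QQ)$ act on $\FF_q$ through an isomorphism with $\mu_p$. This module is generated by $a$ elements, so it is a quotient of $\Gal(M_0/B)$. Let $M$ be the corresponding subfield.

The places of $B$ above $\infty$, $p$ and $\ell$ split completely in $M$. Thus $M$ is totally real and unramified at $p$, and an inertia group $P$ above $\ell$ maps isomorphically onto $\Gal(B/\QQ)$.
\end{proof}

Put $k:=M^P$. This is a totally real field of degree $q$ in which $p$ is unramified. The prime $\fl:=\mathfrak L\cap k$ is totally ramified in $M/k$.

\subsection{The fields $K$ and $K'$}\label{su:K}
Choose a prime $r\neq p$ which splits completely in $M$, and a place $\fr$ of $k$ above $r$. Apply Theorem \ref{t:indiv} with
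$$S_+=\{\fl,\fr\},\qquad S_-=\{v : v\mid p\}\cup\{v : v\mid r,\ v\neq\fr\}.$$
Let $K/k$ be the resulting extension and put $K':=KM$. Then $K'$ is a CM field with maximal totally real subfield $M$, and it is cyclic of degree $p$ over $K$.

Let $\Omega$ be the compositum of $M$ and all the conjugates of $K$. It is a CM field, Galois over $\QQ$. Write
$$\cG:=\Gal(\Omega/\QQ),\qquad H:=\Gal(\Omega/k),\qquad N:=\Gal(\Omega/M).$$
The normal subgroup $N$ is an elementary abelian $2$-group. It contains complex conjugation $c$, which is central in $\cG$. The order of $\Gal(\Omega/B)$ is prime to $p$, so $B$ is the only cyclic extension of $\QQ$ of degree $p$ in $\Omega$. As $B$ is unramified at $p$, we get
\begin{equation}\label{e:disjoint}
\Omega\cap\QQ_\infty=\QQ.
\end{equation}

\begin{lemma}\label{l:big}
We have $\lambda^-(K')\geq(p-1)p^n$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:criterion}, $\mu^-(K)=0$. If $K$ contained $\zeta_p$, we would have $K=k(\zeta_p)$. All places of $k$ above $r$ have completion $\QQ_r$, so they would all decompose in the same way in $K$. This contradicts the choice of $S_\pm$. Hence Theorem \ref{t:kida} applies to $K'/K$.

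The prime $\ell$ splits completely in the $n$th layer of $\QQ_\infty$. By \eqref{e:disjoint}, there are at least $p^n$ places of $M_\infty$ above $\mathfrak L$. Each has ramification index $p$ over $k_\infty$, because $k_\infty/k$ is unramified at $\fl$. Each splits in $K'_\infty$, because $\fl$ splits in $K$.
\end{proof}

Let $\chi\colon N\to\{\pm1\}$ be the character of $K'/M$. It is the restriction of the character of $H$ attached to $K/k$, so it is invariant under conjugation by $H$. For $x\in\cG/H$ we may therefore define
$$\chi_x(g):=\chi(x^{-1}gx),\qquad g\in N.$$
We have $\chi_x(c)=-1$ for all $x$.

\begin{lemma}\label{l:distinct}
The characters $\chi_x$, $x\in\cG/H$, are pairwise distinct.
\end{lemma}

\begin{proof}
It is enough to show that $\chi_x\neq\chi$ for $x\notin H$. Let $\mathfrak R$ be a prime of $\Omega$ above $\fr$, with decomposition group $Z\subset\cG$. Since $r$ splits completely in $M$, we have $Z\subset N$. Now $\chi_x$ is trivial on $Z$ if and only if the place of $k$ below $x^{-1}\mathfrak R$ splits in $K$. By the choice of $S_\pm$, this happens exactly when that place is $\fr$, that is, when $x^{-1}\in HZ=H$.
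\end{proof}

\subsection{The field $F$}\label{su:F}
Let $\tilde P\subset H$ be a subgroup of order $p$. It maps isomorphically onto $H/N=P$. By Lemma \ref{l:M}, its action on $\cG/H$ is that of $\mu_p$ on $\FF_q$. So it has an orbit $I\subset\cG/H$ with $p$ elements. The group
$$N_I:=\bigcap_{x\in I}\Ker\chi_x$$
is normalized by $\tilde P$. Define
$$J:=N_I\tilde P,\qquad F:=\Omega^J.$$

\begin{proposition}\label{p:F}
The field $F$ is a CM field whose degree divides $2^pq$, and
$$\lambda^-(F)\geq\lambda^-(K').$$
\end{proposition}

\begin{proof}
We have $|\cG|=pq|N|$ and $|J|=p|N_I|$, so $[F:\QQ]=q\,[N:N_I]$. This divides $2^pq$, because $N/N_I$ embeds in $\{\pm1\}^I$. Since $J\cap N=N_I$ does not contain $c$, the subfield $F$ of the CM field $\Omega$ is again a CM field.

By \eqref{e:disjoint}, the group $\cG$ acts on $V(\Omega)$. For $x\in\cG/H$, let $W_x\subset V(\Omega)$ be the subspace on which $N$ acts by $\chi_x$. Then $W_x\subset V(\Omega)^-$ and $gW_x=W_{gx}$ for $g\in\cG$. By Lemma \ref{l:inv}, the subspace attached to the trivial coset is $V(K')^-$. Hence every $W_x$ has dimension $\lambda^-(K')$.

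Fix $x\in I$ and consider the map
$$W_x\lra V(\Omega)^-,\qquad y\longmapsto\sum_{g\in\tilde P}gy.$$
The $p$ cosets $gx$ are distinct, so the sum of the spaces $W_{gx}$ is direct by Lemma \ref{l:distinct}. The map is therefore injective. Its image is fixed by $\tilde P$. It is also fixed by $N_I$, which acts trivially on each $W_{gx}$. So the image lies in $(V(\Omega)^-)^J$, which is $V(F)^-$ by Lemma \ref{l:inv}.
\end{proof}

\subsection{The proof of Theorem \ref{t:main}}\label{su:proofmain}

\begin{proof}[{\bf Proof of Theorem \ref{t:main}}]
Let $d$ be a multiple of $2^pq$. Given $n$, take $F$ as above and put $e=d/[F:\QQ]$. Choose a prime $s\equiv1\pmod{2e}$, different from $p$ and unramified in $F$. Let $C$ be the subfield of $\QQ(\zeta_s)$ of degree $e$. It is totally real and totally ramified at $s$, hence linearly disjoint from $F_\infty$. Thus $FC$ is a CM field of degree $d$ with $FC\cap\QQ_\infty=\QQ$. Lemma \ref{l:inv}, Proposition \ref{p:F} and Lemma \ref{l:big} give
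$$\lambda^-(FC)\geq\lambda^-(F)\geq\lambda^-(K')\geq(p-1)p^n.$$
Since $n$ is arbitrary, the theorem follows.
\end{proof}

\begin{thebibliography}{BSW15}

\bibitem[BRR24]{BRR24} O.~Beckwith, M.~Raum and O.~Richter, {\em Imaginary quadratic fields with $\ell$-torsion-free class groups and specified split primes}, Int. Math. Res. Not. (2024).

\bibitem[BSW15]{BSW15} M.~Bhargava, A.~Shankar and X.~Wang, {\em Geometry-of-numbers methods over global fields I: Prehomogeneous vector spaces}, arXiv:1512.03035.

\bibitem[Car86]{Car86} H.~Carayol, {\em Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ecole Norm. Sup. {\bf 19} (1986), 409--468.

\bibitem[DW88]{DW88} B.~Datskovsky and D.~J.~Wright, {\em Density of discriminants of cubic extensions}, J. Reine Angew. Math. {\bf 386} (1988), 116--138.

\bibitem[EJV11]{EJV11} J.~S.~Ellenberg, S.~Jain and A.~Venkatesh, {\em Modeling $\lambda$-invariants by $p$-adic random matrices}, Comm. Pure Appl. Math. {\bf 64} (2011), 1243--1262.

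\bibitem[Fer80]{Fer80} B.~Ferrero, {\em The cyclotomic $\ZZ_2$-extension of imaginary quadratic fields}, Amer. J. Math. {\bf 102} (1980), 447--459.

\bibitem[FW79]{FW79} B.~Ferrero and L.~C.~Washington, {\em The Iwasawa invariant $\mu_p$ vanishes for abelian number fields}, Ann. of Math. {\bf 109} (1979), 377--395.

\bibitem[FLS15]{FLS15} N.~Freitas, B.~V.~Le Hung and S.~Siksek, {\em Elliptic curves over real quadratic fields are modular}, Invent. Math. {\bf 201} (2015), 159--206.

\bibitem[Har74]{Har74} P.~Hartung, {\em Proof of the existence of infinitely many imaginary quadratic fields whose class number is not divisible by $3$}, J. Number Theory {\bf 6} (1974), 276--278.

\bibitem[Hor87]{Hor87} K.~Horie, {\em A note on basic Iwasawa $\lambda$-invariants of imaginary quadratic fields}, Invent. Math. {\bf 88} (1987), 31--38.

\bibitem[HK99]{HK99} K.~Horie and I.~Kimura, {\em On quadratic extensions of number fields and Iwasawa invariants for basic $\ZZ_3$-extensions}, J. Math. Soc. Japan {\bf 51} (1999), 387--402.

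\bibitem[JL70]{JL70} H.~Jacquet and R.~P.~Langlands, {\em Automorphic forms on $\GL(2)$}, Lecture Notes in Math. {\bf 114}, Springer, 1970.

\bibitem[Kha03]{Kha03} C.~Khare, {\em On isomorphisms between deformation rings and Hecke rings}, Invent. Math. {\bf 154} (2003), 199--222.

\bibitem[Kid80]{Kid80} Y.~Kida, {\em $l$-extensions of CM-fields and cyclotomic invariants}, J. Number Theory {\bf 12} (1980), 519--528.

\bibitem[Nai91]{Nai91} H.~Naito, {\em Indivisibility of class numbers of totally imaginary quadratic extensions and their Iwasawa invariants}, J. Math. Soc. Japan {\bf 43} (1991), 185--194.

\bibitem[NSW08]{NSW08} J.~Neukirch, A.~Schmidt and K.~Wingberg, {\em Cohomology of number fields}, 2nd ed., Springer, 2008.

\bibitem[Ram02]{Ram02} R.~Ramakrishna, {\em Deforming Galois representations and the conjectures of Serre and Fontaine--Mazur}, Ann. of Math. {\bf 156} (2002), 115--154.

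\bibitem[Sai09]{Sai09} T.~Saito, {\em Hilbert modular forms and $p$-adic Hodge theory}, Compos. Math. {\bf 145} (2009), 1081--1113.

\bibitem[San93]{San93} J.~W.~Sands, {\em On the non-triviality of the basic Iwasawa $\lambda$-invariant for an infinitude of imaginary quadratic fields}, Acta Arith. {\bf 65} (1993), 243--248.

\bibitem[Ser97]{Ser97} J.-P.~Serre, {\em Lectures on the Mordell--Weil theorem}, 3rd ed., Vieweg, 1997.

\bibitem[Ski09]{Ski09} C.~Skinner, {\em A note on the $p$-adic Galois representations attached to Hilbert modular forms}, Doc. Math. {\bf 14} (2009), 241--258.

\bibitem[SW01]{SW01} C.~Skinner and A.~Wiles, {\em Nearly ordinary deformations of irreducible residual representations}, Ann. Fac. Sci. Toulouse Math. {\bf 10} (2001), 185--215.

\bibitem[Tay89]{Tay89} R.~Taylor, {\em On Galois representations associated to Hilbert modular forms}, Invent. Math. {\bf 98} (1989), 265--280.

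\bibitem[Tay03]{Tay03} R.~Taylor, {\em On icosahedral Artin representations, II}, Amer. J. Math. {\bf 125} (2003), 549--566.

\bibitem[Wil88]{Wil88} A.~Wiles, {\em On ordinary $\lambda$-adic representations associated to modular forms}, Invent. Math. {\bf 94} (1988), 529--573.

\bibitem[Wil15]{Wil15} A.~Wiles, {\em On class groups of imaginary quadratic fields}, J. London Math. Soc. {\bf 92} (2015), 411--426.

\end{thebibliography}
\end{document}
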